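\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Uq}{\mathcal{U}_q}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Spherical functions and the approximation property]{Matrix-valued spherical functions and the approximation property for the quantum analogues of complex simple Lie groups}
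\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Matrix-valued spherical functions for the quantum analogue of $(K\times K,\diag)$ are used to study the Drinfeld double of $K_q$, where $K$ is a compact simple Lie group of rank at least two and $0<q<1$. Along a string of types in the direction of a simple root, the value of the spherical functions on an intertwiner is a polynomial on a $q$-Racah lattice. Its degree is controlled by a Casimir element and its size by the Schur orthogonality relations. It follows that the completely bounded multipliers on $\Rep(K_q)$ converge away from the walls of the Weyl chamber at a uniform exponential rate. Hence $\Rep(K_q)$ and the Drinfeld double are not weakly amenable and do not have the approximation property. An analysis of the coefficients of non-trivial type gives the quantum analogue of Lafforgue's strong property (T). The proofs are the same for all root systems.
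\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Approximation properties separate the simple Lie groups of rank one from those of higher rank. For groups with finite centre, rank one implies weak amenability, see Cowling and Haagerup \cite{CH}, and higher rank excludes it, see Haagerup \cite{Ha}. Lafforgue and de la Salle \cite{LdlS} and Haagerup and de Laat \cite{HL} showed that in higher rank even the much weaker approximation property of Haagerup and Kraus \cite{HK} fails. These results grew out of Lafforgue's strong property (T) \cite{La}, see also \cite{dLdlS}, \cite{Li}, which extends Kazhdan's property (T) to representations of small exponential growth.

The quantum analogue of a complex simple Lie group is the Drinfeld double $D(K_q)$ of the $q$-deformation of its compact form $K$, see \cite{VY}. Approximation properties of $D(K_q)$ correspond to central approximation properties of the discrete dual of $K_q$, see \cite{DKV1}, \cite{DKV2}, \cite{DFY}. They also correspond to properties of the tensor category $\Rep(K_q)$ and of the associated subfactors, see Popa and Vaes \cite{PV}, and \cite{ALW1}, \cite{NY}. In rank one, De Commer, Freslon and Yamashita \cite{DFY} proved weak amenability. In higher rank, Arano \cite{Ar1}, \cite{Ar2} proved property (T) by studying the unitary dual, see also Jones \cite{Jo} for $G_2$. Property (T) does not exclude weak amenability, as $\mathrm{Sp}(n,1)$ shows. The result closest to this paper is due to Arano, de Laat and Wahl \cite{ALW2}: if $K$ has trivial centre, every completely bounded multiplier on $\Rep(K_q)$ has a limit at infinity. This holds in rank one as well, so it is no obstruction by itself. To our knowledge it has remained open whether $\Rep(K_q)$ has the approximation property in higher rank, already for $K=\SU(3)$.

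In this paper we show that it does not, for every $K$ of rank at least two and every $0<q<1$. The reason is that multipliers approach their limit at an exponential rate which is uniform on the unit ball. Together with \cite{DFY} this determines which of the categories $\Rep(K_q)$ are weakly amenable and which have the approximation property. We also prove strong property (T) for $D(K_q)$. This contains Arano's property (T), and it uses no information on the unitary dual.

The method has parallels with the work of Aldenhoven, Koelink and Rom\'an \cite{AKR} on the quantum analogue of $(\SU(2)\times\SU(2),\diag)$. They express the matrix-valued spherical functions through polynomials in one variable, with degrees coming from a three-term recurrence and norms coming from the Schur orthogonality relations. The Casimir elements then lead them to $q$-Racah polynomials. Similar ingredients appear here for $(K\times K,\diag)$, but we let the type of the spherical function vary, which in \cite{AKR} is fixed. No explicit expression for the polynomials is needed. A polynomial of low degree hardly changes between two neighbouring points near the end of a $q$-Racah lattice. A polynomial of high degree is small because of the orthogonality relations, and this is where the rank enters. The overall strategy is Lafforgue's \cite{La}: compare neighbouring points of the Weyl chamber, sum along a path to infinity, and treat the non-trivial types separately. His estimates come from explicit matrices in subgroups of rank two, and the spherical functions take their place.

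Our estimates decay with the distance to the walls of the Weyl chamber. This suffices for the results above, and we claim no decay along the walls. In strong property (T) we consider Hilbert space representations whose restriction to $K_q$ is unitary. The constants blow up as $q\uparrow1$, so the classical theorems are not recovered as limits.

The paper is set up in the following way. Sections \ref{sec:mult} and \ref{sec:Uq} fix the notation for multipliers and for quantised universal enveloping algebras. All results are collected in Section \ref{sec:main}. The statements on spherical functions are proved in Section \ref{sec:sph}, those on multipliers in Section \ref{sec:cb}, and strong property (T) in Section \ref{sec:T}. Appendix \ref{app:cgc} has the Clebsch-Gordan coefficients that we need, and Appendix \ref{app:int} has an interpolation estimate.

Inner products are linear in the second entry, and $(q^2;q^2)_\infty=\prod_{k\geq1}(1-q^{2k})$. The letter $C$ stands for a constant which depends only on $K$ and $q$, and which may change from line to line.

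\section{Multipliers and approximation properties}\label{sec:mult}

We refer to \cite{NT} for rigid $C^*$-tensor categories. Let $\cC$ be such a category, with simple unit $\mathbf 1$. For an object $V$ we fix a standard solution $R_V\in\Hom(\mathbf 1,\bar V\otimes V)$, $\bar R_V\in\Hom(\mathbf 1,V\otimes\bar V)$ of the conjugate equations, so that $\|R_V\|^2=\|\bar R_V\|^2=d(V)$. The categorical trace $\Tr$ satisfies $\Tr(1_V)=d(V)$, and it can be computed by partial traces from the left or from the right. The rotation of $Y\in\Hom(U\otimes V,U'\otimes V')$ is
\[
\widehat Y=(1_{\bar U}\otimes1_{U'}\otimes\bar R_{V'}^*)(1_{\bar U}\otimes Y\otimes1_{\bar V'})(R_U\otimes1_V\otimes1_{\bar V'})\in\Hom(V\otimes\bar V',\bar U\otimes U').
\]
It satisfies $\Tr((\widehat Y_1)^*\widehat Y_2)=\Tr(Y_1^*Y_2)$. A function $\varphi$ on the set of classes of irreducible objects gives endomorphisms $\varphi_V$, acting on each isotypic component of $V$ by the corresponding value of $\varphi$.

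\begin{definition}\label{def:cb}
Let $\|\varphi\|_{\cb}\in[0,\infty]$ be the least constant such that
\[
\|\widehat{Y\varphi_{U\otimes V}}\|\leq\|\varphi\|_{\cb}\|\widehat Y\|
\]
for all objects $U,V,U',V'$ and all $Y\in\Hom(U\otimes V,U'\otimes V')$. The functions with $\|\varphi\|_{\cb}<\infty$ form the space $M(\cC)$ of completely bounded multipliers.
\end{definition}

This is the definition of \cite[\S3]{PV} rewritten by Frobenius reciprocity. Matrix amplifications are accounted for by direct sums of objects. We have $\|\varphi\|_\infty\leq\|\varphi\|_{\cb}$. Let $M_*(\cC)$ be the closed linear span of the point evaluations in $M(\cC)^*$. It is a predual of $M(\cC)$, see \cite{ALW1}. The category is \emph{weakly amenable} if the constant function $1$ is the pointwise limit of a bounded net of finitely supported multipliers. It has the \emph{approximation property} if $1$ lies in the closure of the finitely supported multipliers for the weak$^*$-topology given by $M_*(\cC)$. The first property implies the second.

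The following known results are used only in Corollaries \ref{cor:double} and \ref{cor:class}. A discrete quantum group has the central version of one of these properties if the approximating finitely supported multipliers can be taken central.

\begin{theorem}\label{thm:known}
Let $\mathbb G$ be a compact quantum group.

\noindent{\rm(i)} \cite[Prop.~6.1]{PV} The space $M(\Rep(\mathbb G))$ is isometrically the space of central completely bounded multipliers of the discrete dual of $\mathbb G$.

\noindent{\rm(ii)} \cite{DKV2} The Drinfeld double $D(\mathbb G)$ is weakly amenable, respectively has the approximation property, if and only if the discrete dual of $\mathbb G$ has the central version of this property.

\noindent{\rm(iii)} \cite{DFY} The discrete dual of $\SU_q(2)$ is centrally weakly amenable.
\end{theorem}

For $\cC=\Rep(\mathbb G)$ we describe representations of the double by half-braidings.

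\begin{definition}\label{def:rep}
A representation of $D(\mathbb G)$ is a pair $(Z,c)$, where $Z$ is a Hilbert space direct sum of objects of $\cC$, and $c_V\colon V\otimes Z\to Z\otimes V$, $V\in\cC$, are bounded intertwiners which are natural in $V$ and satisfy
\[
c_{\mathbf 1}=1,\qquad c_{V\otimes W}=(c_V\otimes1_W)(1_V\otimes c_W).
\]
Let $Z_0\subset Z$ be the space of $\mathbb G$-fixed vectors. A vector $\xi\in Z_0$ is invariant if $c_V(v\otimes\xi)=\xi\otimes v$ for all $V$ and all $v\in V$.
\end{definition}

The unitary representations of $D(\mathbb G)$ are those for which all $c_V$ are unitary, see \cite{NY}.

\section{Quantised universal enveloping algebra}\label{sec:Uq}

The facts in this section can be found in \cite{KS}, \cite{NT}. Let $K$ be a compact connected Lie group whose complexified Lie algebra $\g$ is simple. Let $X$ be its weight lattice, $X_+$ the set of dominant weights and $Q\subset X$ the root lattice. The simple roots are $\alpha_i$, and $2\rho$ is the sum of the positive roots. Short roots have squared length $2$. For $\lambda\in X$ put
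\[
|\lambda|=\sum_i(\lambda,\alpha_i^\vee),\qquad h(\lambda)=\min_i\,(\lambda,\alpha_i^\vee),
\]
so that $h$ measures the distance to the walls.

Fix $0<q<1$ and put $q_i=q^{(\alpha_i,\alpha_i)/2}\leq q$. The Hopf $*$-algebra $\Uq(\g)$ has generators $E_i$, $F_i$, $K_i^{\pm1}$ with the usual relations, and
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i,\qquad K_i^*=K_i.
\]
From now on $\cC=\Rep(K_q)$ is the category of finite-dimensional unitary modules with weights in $X$. The weight spaces are denoted by $V[\omega]$. The irreducible module $V_\lambda$, $\lambda\in X_+$, has a highest weight vector $v_\lambda$ of norm one. The quantum dimension is
\begin{equation}\label{eq:qdim}
d(V)=\sum_\omega\dim V[\omega]\,q^{-(\omega,2\rho)}.
\end{equation}
For $d_\lambda=d(V_\lambda)$ the Weyl character formula gives
\begin{equation}\label{eq:qdim2}
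1\leq q^{(\lambda,2\rho)}d_\lambda=\prod_{\alpha>0}\frac{1-q^{2(\lambda+\rho,\alpha)}}{1-q^{2(\rho,\alpha)}}\leq C.
\end{equation}

We take the universal $R$-matrix $\mathcal R$ which maps a tensor product $v\otimes w$ of vectors of weights $\omega$, $\omega'$ to $q^{(\omega,\omega')}v\otimes w$ plus terms in which the weight of $v$ is lowered and the weight of $w$ is raised. Then
\begin{equation}\label{eq:ribbon}
\mathcal R_{21}\mathcal R=q^{\gamma(\kappa)-\gamma(\tau)-\gamma(\lambda)}\quad\text{on }V_\kappa\subset V_\tau\otimes V_\lambda,\qquad\gamma(\lambda)=(\lambda,\lambda+2\rho).
\end{equation}

Let $\mathcal U_i\cong\mathcal U_{q_i}(\mathfrak{su}(2))$ be the subalgebra generated by $E_i$, $F_i$, $K_i^{\pm1}$. Its Casimir element
\[
\Omega_i=(q_i-q_i^{-1})^2F_iE_i+q_iK_i+q_i^{-1}K_i^{-1}
\]
acts by $q_i^{m+1}+q_i^{-m-1}$ in the irreducible representation of dimension $m+1$. For $\mu\in X_+$ and $m=(\mu,\alpha_i^\vee)$, this representation is realised in $W_\mu=\bigoplus_{k\geq0}V_\mu[\mu-k\alpha_i]$. It has the orthonormal basis $e_k=F_i^kv_\mu/\|F_i^kv_\mu\|$, $0\leq k\leq m$, and
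\begin{equation}\label{eq:rankone}
K_ie_k=q_i^{m-2k}e_k,\qquad\|E_ie_k\|^2=q_i^{3-2k}\frac{(1-q_i^{2k})(1-q_i^{2(m-k+1)})}{(1-q_i^2)^2}.
\end{equation}

\section{The approximation property and strong property (T) for $D(K_q)$}\label{sec:main}

This section collects the results. We start with the spherical functions, since Theorem \ref{thm:key} is the source of everything else.

Fix a simple root $\alpha_i$ and $\mu,\nu\in X_+$. Throughout the paper we put
\begin{equation}\label{eq:string}
\begin{gathered}
m=(\mu,\alpha_i^\vee),\qquad n=(\nu,\alpha_i^\vee),\qquad J=\min(m,n),\\
\lambda_j=\mu+\nu-j\alpha_i,\qquad y_j=q_i^{2j}+q_i^{2(m+n+1-j)},\qquad0\leq j\leq J.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:branch}
For $0\leq j\leq J$ the module $V_{\lambda_j}$ occurs exactly once in $V_\mu\otimes V_\nu$. If $\beta_j\colon V_{\lambda_j}\to V_\mu\otimes V_\nu$ is an isometric intertwiner, then $W_\mu\otimes W_\nu=\bigoplus_{j=0}^J\beta_jW_{\lambda_j}$.
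\end{lemma}

This standard branching rule is recalled in Appendix \ref{app:cgc}.

\begin{definition}\label{def:sph}
The matrix-valued spherical function of type $\lambda_j$ associated to $(\mu,\nu)$ is
\[
\Phi^{\lambda_j}_{\mu,\nu}\colon\End_\CC(V_\mu\otimes V_\nu)\to\End_\CC(V_{\lambda_j}),\qquad T\mapsto\beta_j^*T\beta_j.
\]
\end{definition}

Composing with the representation on $V_\mu\otimes V_\nu$ gives a function on $\Uq(\g)\otimes\Uq(\g)$. For $K=\SU(2)$ these are the functions of \cite[Def.~4.4]{AKR}, once the coideal subalgebra used there is identified with the diagonal as in \cite[Rem.~4.2]{AKR}.

If $T$ is an intertwiner, then $\Phi^{\lambda_j}_{\mu,\nu}(T)$ is a scalar. We consider intertwiners of the form
\begin{equation}\label{eq:T}
T=(b\otimes1)(1\otimes a),\qquad a\in\Hom(V_\nu,Z\otimes V_\nu),\quad b\in\Hom(V_\mu\otimes Z,V_\mu),
\end{equation}
where $Z$ is a Hilbert space direct sum of objects of $\cC$.

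\begin{proposition}\label{prop:pol}
Let $T$ be as in \eqref{eq:T} with $Z$ irreducible. Let $p$ be the polynomial of degree at most $J$ with $p(y_j)=\Phi^{\lambda_j}_{\mu,\nu}(T)$ for $0\leq j\leq J$.

\noindent{\rm(i)} If $p\neq0$ has degree $s$, then $s\alpha_i$ is a weight of $Z$.

\noindent{\rm(ii)} We have $\displaystyle\sum_{j=0}^Jd_{\lambda_j}|p(y_j)|^2\leq\frac{d_\mu d_\nu}{d(Z)}\|a\|^2\|b\|^2$.
\end{proposition}

In rank one, $p$ is a multiple of a $q$-Racah polynomial, see \cite{KR}, and (ii) is the formula for its squared norm. In higher rank, $d(Z)$ grows faster with the degree, and this gives the following estimate.

\begin{theorem}\label{thm:key}
Assume $\rk\,\g\geq2$. For all $\mu$, $\nu$, $i$, all $T$ as in \eqref{eq:T} and $1\leq j\leq J$ we have
\[
\bigl|\Phi^{\lambda_j}_{\mu,\nu}(T)-\Phi^{\lambda_{j-1}}_{\mu,\nu}(T)\bigr|\leq Cq_i^{\,j}\|a\|\,\|b\|.
\]
\end{theorem}

Proposition \ref{prop:pol} and Theorem \ref{thm:key} are proved in Section \ref{sec:sph}. The constant does not depend on $Z$, so that Theorem \ref{thm:key} is a bound for an operator norm. In Section \ref{sec:cb} we insert this bound in Definition \ref{def:cb} and obtain the first main result.

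\begin{theorem}\label{thm:cb}
Assume $\rk\,\g\geq2$. For every $\varphi\in M(\Rep(K_q))$ there is a function $\varphi_\infty$ on the finite group $X/Q$ such that
\[
|\varphi(\lambda)-\varphi_\infty(\lambda+Q)|\leq Cq^{h(\lambda)/10}\|\varphi\|_{\cb},\qquad\lambda\in X_+.
\]
The category $\Rep(K_q)$ does not have the approximation property. In particular, it is not weakly amenable.
\end{theorem}

\begin{corollary}\label{cor:double}
Assume $\rk\,\g\geq2$. The discrete dual of $K_q$ does not have the central approximation property. The Drinfeld double $D(K_q)$ is not weakly amenable and does not have the approximation property.
\end{corollary}

The discrete dual of $K_q$ is amenable, see \cite[\S2.7]{NT}. So amenability of a discrete quantum group does not imply the central approximation property. Combining Theorem \ref{thm:cb} with the rank one case gives the same classification as for complex Lie groups.

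\begin{corollary}\label{cor:class}
For a simply connected compact semisimple Lie group $G$ the following are equivalent: {\rm(i)} $\Rep(G_q)$ is weakly amenable; {\rm(ii)} $\Rep(G_q)$ has the approximation property; {\rm(iii)} $G$ is a product of copies of $\SU(2)$.
\end{corollary}

Next let $(Z,c)$ be a representation of $D(K_q)$. By Schur's lemma there are bounded operators $\pi_\lambda$ on $Z_0$ with
\begin{equation}\label{eq:pi}
(\eta^*\otimes1)\,c_{V_\lambda}(1\otimes\xi)=\langle\eta,\pi_\lambda\xi\rangle1_{V_\lambda},\qquad\xi,\eta\in Z_0.
\end{equation}
We extend $\pi_\lambda$ by zero on $Z_0^\perp$. It is the analogue of the average of the representation over a double coset of $K$. Fix a set $S\subset X_+$ of representatives of $X/Q$, and put
\[
\varepsilon_0=\frac{\log(1/q)}{40\,\rk\,\g}.
\]
The second main result is strong property (T).

\begin{theorem}\label{thm:T}
Assume $\rk\,\g\geq2$. Let $(Z,c)$ be a representation of $D(K_q)$, and assume that for some $L\geq1$ we have $\|c_{V_\lambda}\|\leq Le^{\varepsilon_0|\lambda|}$ for all $\lambda\in X_+$. Then there is an idempotent $\Pi$ on $Z$, whose range is the space of invariant vectors, such that
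\[
\Bigl\|\frac1{|S|}\sum_{\lambda\in S}\pi_{\lambda+2t\rho}-\Pi\Bigr\|\leq CL^2q^{t/10},\qquad t\in\NN.
\]
Moreover, $(\Pi\otimes1)c_V=c_V(1\otimes\Pi)$ for all $V$.
\end{theorem}

The convergence is uniform over all representations with the same $L$, as in Lafforgue's definition \cite{La}. The existence of the limit follows directly from Theorem \ref{thm:key}. To identify its range we also need values of the spherical functions which are not scalar, see Section \ref{sec:T}.

\subsection{Examples}
We look at the two smallest cases.

\subsubsection{Example: $K=\SU(2)$}
For $Z$ of spin $s$ the dimension $d(Z)$ is of order $q^{-2s}$. Proposition \ref{prop:pol}(ii) gives $|p(y_j)|\leq Cq^{s-j}\|a\|\|b\|$, which does not decay for $s=j$. By Theorem \ref{thm:known}(iii) the conclusion of Theorem \ref{thm:cb} is false in this case.

\subsubsection{Example: $K=\SU(3)$}
Write $\varphi(k,l)=\varphi(k\varpi_1+l\varpi_2)$, where $\varpi_1$, $\varpi_2$ are the fundamental weights. Take $i=1$, $\mu=l\varpi_1$, $\nu=(k+l)\varpi_1$ and $j=l$. Proposition \ref{prop:step} below gives
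\[
|\varphi(k,l)-\varphi(k+2,l-1)|\leq Cq^l\|\varphi\|_{\cb},\qquad k\geq0,\ l\geq1.
\]
This has the form of the estimate in \cite{La}, \cite{LdlS} for $\SL(3)$ over a non-archimedean local field, with $q^{-2}$ in the role of the cardinality of the residue field.

\section{Spherical functions along a root string}\label{sec:sph}

We keep the notation \eqref{eq:string}. The points $y_0>y_1>\dots>y_J$ are distinct by \eqref{eq:nodes}, so the polynomial $p$ of Proposition \ref{prop:pol} is well defined.

\subsection{The action of the Casimir element}

\begin{proof}[Proof of Proposition \ref{prop:pol}(i)]
The operator $D=q_i^{m+n+1}\Delta(\Omega_i)$ acts on $\beta_jW_{\lambda_j}$ by $y_j$, since $(\lambda_j,\alpha_i^\vee)=m+n-2j$. By multiplicity one, $T$ acts on the same space by $p(y_j)$. So Lemma \ref{lem:branch} gives $T=p(D)$ on $W_\mu\otimes W_\nu$.

Consider the weight space of weight $\lambda_J$, with basis $u_k=e_k\otimes e_{J-k}$, $0\leq k\leq J$. From
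\[
\Delta(F_iE_i)=F_iE_i\otimes K_i^{-1}+K_i\otimes F_iE_i+F_iK_i\otimes K_i^{-1}E_i+E_i\otimes F_i
\]
we see that $D$ is tridiagonal in this basis, and that $\langle u_{k+1},Du_k\rangle\neq0$ for $k<J$. If $p$ has degree $s\leq J$, only its leading term contributes to $\langle u_s,p(D)u_0\rangle$. Hence $\langle u_s,Tu_0\rangle\neq0$. By \eqref{eq:T} the vector $(1\otimes e_{J-s}^*)\,a\,e_J\in Z$ is then non-zero, and it has weight $-s\alpha_i$. The set of weights is invariant under the Weyl group, so $s\alpha_i$ is a weight of $Z$.
\end{proof}

\subsection{Orthogonality relations}

\begin{proof}[Proof of Proposition \ref{prop:pol}(ii)]
By Schur's lemma $a^*a=\|a\|^21$ and $bb^*=\|b\|^21$. The left partial trace of $b^*b\in\End(V_\mu\otimes Z)$ is an intertwiner of the irreducible module $Z$. So it is the scalar $\Tr(b^*b)/d(Z)=d_\mu\|b\|^2/d(Z)$. Therefore
\[
\Tr(T^*T)=\Tr\bigl((1\otimes a^*)(b^*b\otimes1)(1\otimes a)\bigr)=\frac{d_\mu\|b\|^2}{d(Z)}\Tr(a^*a)=\frac{d_\mu d_\nu}{d(Z)}\|a\|^2\|b\|^2.
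\]
The left hand side is a sum of non-negative contributions of the isotypic components of $V_\mu\otimes V_\nu$, and $V_{\lambda_j}$ contributes $d_{\lambda_j}|p(y_j)|^2$.
\end{proof}

\subsection{Comparison of neighbouring types}

The next lemma is the only place where we use the assumption on the rank.

\begin{lemma}\label{lem:dim}
Assume $\rk\,\g\geq2$. If $s\alpha_i$ is a weight of $Z\in\cC$, $s\geq0$, then $d(Z)\geq q_i^{-4s}$.
\end{lemma}

\begin{proof}
The Dynkin diagram is connected, so there is a simple root $\alpha'\neq\alpha_i$ with $(\alpha_i,\alpha')<0$. Then $2|(\alpha_i,\alpha')|\geq(\alpha_i,\alpha_i)$. The reflection $\omega$ of $s\alpha_i$ with respect to $\alpha'$ is a weight of $Z$. Since $(\alpha,2\rho)=(\alpha,\alpha)$ for a simple root $\alpha$,
\[
(\omega,2\rho)=s\bigl((\alpha_i,\alpha_i)+2|(\alpha_i,\alpha')|\bigr)\geq2s(\alpha_i,\alpha_i).
\]
Now keep only the term of $\omega$ in \eqref{eq:qdim}.
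\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Write $Z=\bigoplus_\iota Z_\iota$ as an orthogonal sum of irreducible modules, and let $a_\iota$, $b_\iota$ be the components of $a$, $b$. Then $T=\sum_\iota(b_\iota\otimes1)(1\otimes a_\iota)$. As $a_\iota^*a_\iota$ and $b_\iota b_\iota^*$ are scalars, we have $\sum_\iota\|a_\iota\|^2=\|a\|^2$ and $\sum_\iota\|b_\iota\|^2=\|b\|^2$. By the Cauchy-Schwarz inequality we can assume that $Z$ is irreducible and that $\|a\|=\|b\|=1$.

We can also assume $p\neq0$. Let $s$ be its degree. By \eqref{eq:qdim2} we have $d_\mu d_\nu/d_{\lambda_k}\leq Cq_i^{-2k}$. So Proposition \ref{prop:pol} and Lemma \ref{lem:dim} give
\begin{equation}\label{eq:pbound}
|p(y_k)|\leq Cq_i^{2s-k},\qquad0\leq k\leq J.
\end{equation}
If $s\geq j$, both $|p(y_j)|$ and $|p(y_{j-1})|$ are at most $Cq_i^{\,j}$ by \eqref{eq:pbound}. If $s<j$, then Lemma \ref{lem:int} in base $q_i$ with $N=m+n+1$, together with \eqref{eq:pbound}, gives
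\[
|p(y_j)-p(y_{j-1})|\leq Cq_i^{2(j-s)}\sum_{k=0}^sq_i^{2s-k}\leq Cq_i^{2j-s}\leq Cq_i^{\,j}.\qedhere
\]
\end{proof}

\section{Completely bounded multipliers}\label{sec:cb}

In Sections \ref{sec:cb} and \ref{sec:T} we assume $\rk\,\g\geq2$.

\subsection{One step in the Weyl chamber}

\begin{proposition}\label{prop:step}
For $\varphi\in M(\cC)$ and $1\leq j\leq J$ we have $|\varphi(\lambda_j)-\varphi(\lambda_{j-1})|\leq Cq_i^{\,j}\|\varphi\|_{\cb}$.
\end{proposition}

\begin{proof}
Abbreviate $R_\mu=R_{V_\mu}$ and $\bar R_\mu=\bar R_{V_\mu}$, and put
\[
Y=d_{\lambda_j}^{-1}\beta_j\beta_j^*-d_{\lambda_{j-1}}^{-1}\beta_{j-1}\beta_{j-1}^*\in\End(V_\mu\otimes V_\nu).
\]
The norm of $\widehat Y$ is the maximum of the absolute values of the scalars $w^*\widehat Yu$, where $Z$ is irreducible and $u\colon Z\to V_\nu\otimes\bar V_\nu$, $w\colon Z\to\bar V_\mu\otimes V_\mu$ are isometric intertwiners. For such $u$ and $w$ put
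\[
a=(u^*\otimes1)(1\otimes R_\nu),\qquad b=(\bar R_\mu^*\otimes1)(1\otimes w),
\]
and define $T$ by \eqref{eq:T}. The conjugate equations give $\widehat T=wu^*$. Moreover, $\Tr(a^*a)=\Tr(bb^*)=d(Z)$, so that $\|a\|\|b\|=d(Z)(d_\mu d_\nu)^{-1/2}$. Theorem \ref{thm:key} gives
\[
|w^*\widehat Yu|=\frac{|\Tr((\widehat T)^*\widehat Y)|}{d(Z)}=\frac{|\Tr(T^*Y)|}{d(Z)}
=\frac{|\Phi^{\lambda_j}_{\mu,\nu}(T)-\Phi^{\lambda_{j-1}}_{\mu,\nu}(T)|}{d(Z)}\leq\frac{Cq_i^{\,j}}{\sqrt{d_\mu d_\nu}}.
\]
So $\|\widehat Y\|\leq Cq_i^{\,j}(d_\mu d_\nu)^{-1/2}$. For $Y'=Y\varphi_{V_\mu\otimes V_\nu}$ we find
\[
|\varphi(\lambda_j)-\varphi(\lambda_{j-1})|=|\Tr(Y')|=|R_\mu^*\,\widehat{Y'}\,\bar R_\nu|\leq\sqrt{d_\mu d_\nu}\,\|\varphi\|_{\cb}\|\widehat Y\|.\qedhere
\]
\end{proof}

A weight far from the walls lies far out on many strings.

\begin{lemma}\label{lem:choice}
Let $\lambda\in X_+$ with $k=\lfloor h(\lambda)/10\rfloor\geq1$, and let $k\leq j\leq2k$. Put $\mu=2k\rho$ and $\nu=\lambda+j\alpha_i-\mu$. Then $\mu,\nu\in X_+$ and
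\[
m=2k,\qquad n-j\geq8k,\qquad\lambda_j=\lambda,\qquad\lambda_{j-1}=\lambda+\alpha_i,\qquad|\mu|+|\nu|\leq2|\lambda|.
\]
\end{lemma}

\begin{proof}
Note that $2\rho\in Q$. We have $n\geq10k+2j-2k$. The entries of the Cartan matrix are at least $-3$, so $(\nu,\alpha_l^\vee)\geq10k-3j-2k\geq0$ for $l\neq i$. Finally, $|\mu|+|\nu|\leq|\lambda|+2j\leq2|\lambda|$.
\end{proof}

\subsection{Summation of the steps}

\begin{lemma}\label{lem:sum}
Let $0\leq\varepsilon\leq\varepsilon_0$ and put $\Gamma(\lambda)=e^{2\varepsilon|\lambda|}q^{h(\lambda)/10}$. Let $\varphi$ be a function on $X_+$ with values in a Banach space, such that
\[
\|\varphi(\lambda)-\varphi(\lambda+\alpha_i)\|\leq A\,\Gamma(\lambda)
\]
for all $i$ and all $\lambda$ with $h(\lambda)\geq10$. Then for $\lambda\in X$ the limit $\varphi_\infty(\lambda+Q)=\lim_{t\to\infty}\varphi(\lambda+2t\rho)$ exists and depends only on $\lambda+Q$. There is $h_0$, depending only on $\g$, such that $\|\varphi(\lambda)-\varphi_\infty(\lambda+Q)\|\leq CA\,\Gamma(\lambda)$ for $h(\lambda)\geq h_0$.
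\end{lemma}

\begin{proof}
We have $|2\rho|=2\,\rk\,\g$ and $h(\lambda+2\rho)=h(\lambda)+2$. By the choice of $\varepsilon_0$,
\begin{equation}\label{eq:Gamma}
\Gamma(\lambda+2t\rho)\leq q^{t/10}\,\Gamma(\lambda),\qquad\lambda\in X,\ t\in\NN.
\end{equation}
Fix $\omega\in Q$, and join $0$ to $\omega$ by a path with steps $\pm\alpha_i$. Translating the path by $\lambda$ gives $\|\varphi(\lambda)-\varphi(\lambda+\omega)\|\leq C_\omega A\,\Gamma(\lambda)$ as soon as $h(\lambda)$ exceeds a bound depending on $\omega$. For $\omega=2\rho$ we sum this over $\lambda+2t\rho$, $t\geq0$, using \eqref{eq:Gamma}. This gives the limit and the estimate. For general $\omega$ we apply it to $\lambda+2t\rho$ and let $t\to\infty$, which shows that $\lambda$ and $\lambda+\omega$ give the same limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cb}]
By Proposition \ref{prop:step} and Lemma \ref{lem:choice} we can apply Lemma \ref{lem:sum} with $\varepsilon=0$ and $A=C\|\varphi\|_{\cb}$. This proves the estimate for $h(\lambda)\geq h_0$. For the other $\lambda$ it follows from $\|\varphi\|_\infty\leq\|\varphi\|_{\cb}$.

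In particular, the evaluations at $2t\rho$ converge in the norm of $M(\cC)^*$ to the functional $\varphi\mapsto\varphi_\infty(Q)$. So this functional belongs to $M_*(\cC)$. It vanishes on the finitely supported multipliers, and its value on the constant function $1$ is $1$. Hence $\cC$ does not have the approximation property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:double}]
The central multipliers form a weak$^*$-closed subspace of the completely bounded multipliers of the discrete dual, and the point evaluations are weak$^*$-continuous on it. The weak$^*$-continuous functionals on such a subspace form a norm closed space. By Theorem \ref{thm:known}(i) and Theorem \ref{thm:cb}, $\varphi\mapsto\varphi_\infty(Q)$ is one of them. So the central approximation property fails, and hence so does central weak amenability. Now apply Theorem \ref{thm:known}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
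We know that (i) implies (ii). For a simple factor $K$ of $G$, the category $\Rep(K_q)$ is a full tensor subcategory of $\Rep(G_q)$. Restriction of multipliers is contractive by Definition \ref{def:cb}, and it is compatible with point evaluations, so it is weak$^*$-continuous. Hence (ii) passes to $\Rep(K_q)$, and Theorem \ref{thm:cb} gives (iii). Finally, (iii) implies (i) by Theorem \ref{thm:known}(i) and (iii), since the completely bounded norm is multiplicative on tensor products of maps.
\end{proof}

\section{Coefficients of non-trivial type and strong property (T)}\label{sec:T}

Let $(Z,c)$ be as in Theorem \ref{thm:T}, and let $\Gamma$ be as in Lemma \ref{lem:sum} with $\varepsilon=\varepsilon_0$. In the first three subsections we fix $\tau\in X_+$, $\tau\neq0$. The constants $C_\tau$ and the constants in $O(\cdot)$ depend only on $K$, $q$ and $\tau$.

\subsection{Expectation values}

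For $f\in\Hom(V_\lambda,V_\tau\otimes V_\lambda)$ the expectation value, cf. \cite{EV}, is
\[
\langle f\rangle=(1\otimes v_\lambda^*)fv_\lambda\in V_\tau[0].
\]
The scalars $f^*f'$ define an inner product on this space of intertwiners, and $\|f\|=\|fv_\lambda\|$.

\begin{lemma}\label{lem:exp}
There is $h_\tau$ such that for $h(\lambda)\geq h_\tau$ the map $f\mapsto\langle f\rangle$ is a bijection onto $V_\tau[0]$, and $\|\langle f\rangle\|\leq\|f\|\leq C_\tau\|\langle f\rangle\|$.
\end{lemma}

\begin{proof}
The first inequality is clear. For $f\neq0$ write $fv_\lambda=\sum_\omega x_\omega$ with $x_\omega\in V_\tau[\omega]\otimes V_\lambda[\lambda-\omega]$, and take $\omega$ minimal with $x_\omega\neq0$. From $\Delta(E_l)fv_\lambda=0$ we get $(1\otimes E_l)x_\omega=0$ for all $l$, so $\omega=0$. Hence the map is injective.

Let $\zeta\in V_\tau[0]$ be a unit vector, and let $w_\kappa$ be the squared norm of the projection of $\zeta\otimes v_\lambda$ onto the isotypic component of type $\kappa$. The projection for $\kappa=\lambda$ has the form $f_\zeta v_\lambda$ for an intertwiner $f_\zeta$, and $\zeta\mapsto f_\zeta$ is the adjoint of $f\mapsto\langle f\rangle$. So it suffices to bound $w_\lambda$ from below.

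The operator $\mathcal R$ fixes $\zeta\otimes v_\lambda$, and $\mathcal R_{21}$ changes it by a vector orthogonal to it. By \eqref{eq:ribbon},
\[
1=\langle\zeta\otimes v_\lambda,\mathcal R_{21}\mathcal R(\zeta\otimes v_\lambda)\rangle=\sum_\kappa w_\kappa\,q^{\gamma(\kappa)-\gamma(\tau)-\gamma(\lambda)}.
\]
If $w_\kappa\neq0$ and $\kappa\neq\lambda$, then $\kappa-\lambda$ is a non-zero sum of simple roots, so that $\gamma(\kappa)-\gamma(\lambda)\geq2h(\lambda)$. Since $\sum_\kappa w_\kappa=1$, we find $w_\lambda\geq q^{\gamma(\tau)}-q^{2h(\lambda)}$.
\end{proof}

\subsection{The spherical functions on tensor operators}

We use the notation \eqref{eq:string} and assume $h(\mu)\geq h_\tau$. For $\zeta\in V_\tau[0]$ let $f\in\Hom(V_\mu,V_\tau\otimes V_\mu)$ be the intertwiner with $\langle f\rangle=\zeta$. Applying $\Phi^{\lambda_j}_{\mu,\nu}$ to the components of $f\otimes1$ gives
\[
f_j=(1\otimes\beta_j^*)(f\otimes1)\beta_j\in\Hom(V_{\lambda_j},V_\tau\otimes V_{\lambda_j}).
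\]
Define the linear map $A_j$ on $V_\tau[0]$ by $A_j\zeta=\langle f_j\rangle$. Then $\|A_j\|\leq C_\tau$ by Lemma \ref{lem:exp}.

\begin{lemma}\label{lem:A}
Let $1\leq j\leq J$ and $x=q_i^{2(m-j+1)}$. Then
\[
A_j=1-q_i^{-3}x\,E_i^*E_i+O\bigl(x\,(x+q_i^{2j}+q_i^{2(n-j)})\bigr).
\]
\end{lemma}

\begin{proof}
Write $\beta_jv_{\lambda_j}=\sum_{k=0}^jC_k\,e_k\otimes e_{j-k}$. Then
\[
A_j\zeta=\sum_{k=0}^j|C_k|^2g_k,\qquad g_k=(1\otimes e_k^*)fe_k,
\]
with $g_0=\zeta$ and $\|g_k\|\leq C_\tau\|\zeta\|$. To find $g_1$, write $fv_\mu=\zeta\otimes v_\mu+\zeta_1\otimes F_iv_\mu+\cdots$, where the remaining terms have other weights in the second leg. We have $E_iF_iv_\mu=[m]v_\mu$ with $[m]=(q_i^m-q_i^{-m})/(q_i-q_i^{-1})$. So $\Delta(E_i)fv_\mu=0$ gives $\zeta_1=-q_i^{-2}[m]^{-1}E_i\zeta$. The coefficient of $F_iv_\mu$ in $fF_iv_\mu=\Delta(F_i)fv_\mu$ is
\[
g_1=\zeta+q_i^{2-m}F_i\zeta_1=\zeta-\frac{1-q_i^2}{q_i^3(1-q_i^{2m})}E_i^*E_i\zeta,
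\]
where we use $E_i^*E_i=q_i^2F_iE_i$ on $V_\tau[0]$.

By \eqref{eq:cgc} we have $|C_k|^2\leq x^k(q_i^2;q_i^2)_\infty^{-2}$. Since $x\leq q_i^2$ and $\sum_k|C_k|^2=1$, this gives $\sum_{k\geq2}|C_k|^2=O(x^2)$ and $|C_0|^2=1+O(x)$. Again by \eqref{eq:cgc},
\[
|C_1|^2=|C_0|^2\,x\,\frac{(1-q_i^{2j})(1-q_i^{2(n-j+1)})}{(1-q_i^2)(1-q_i^{2m})}.
\]
Insert this in $A_j\zeta-\zeta=\sum_{k\geq1}|C_k|^2(g_k-\zeta)$, and use $m\geq j$.
\end{proof}

\subsection{Decay of the coefficients}

Let $\xi\in Z_0$ and let $\eta\colon Z\to V_\tau$ be an intertwiner, both of norm at most one. The coefficient of type $\tau$ is
\begin{equation}\label{eq:H}
H_V=(\eta\otimes1)\,c_V(1\otimes\xi)\in\Hom(V,V_\tau\otimes V).
\end{equation}
It is natural in $V$. We write $H_\lambda=H_{V_\lambda}$, so that $\|H_\lambda\|\leq Le^{\varepsilon_0|\lambda|}$.

\begin{proposition}\label{prop:decay}
For all $\lambda\in X_+$ we have $\|H_\lambda\|\leq C_\tau L^2\,\Gamma(\lambda)$.
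\end{proposition}

\begin{proof}
We can assume that $h(\lambda)$ is large in terms of $\tau$. By Lemma \ref{lem:exp} there is a unique $\theta(\lambda)\in V_\tau[0]$ such that $f^*H_\lambda=\langle\langle f\rangle,\theta(\lambda)\rangle$ for all $f\in\Hom(V_\lambda,V_\tau\otimes V_\lambda)$, and
\begin{equation}\label{eq:theta}
\|H_\lambda\|\leq\|\theta(\lambda)\|\leq C_\tau\|H_\lambda\|.
\end{equation}

Fix $i$, and take $k$, $j$, $\mu$, $\nu$ as in Lemma \ref{lem:choice}. For $f\in\Hom(V_\mu,V_\tau\otimes V_\mu)$ with $\langle f\rangle=\zeta$ put
\[
a=c_{V_\nu}(1\otimes\xi),\qquad b=f^*(\eta\otimes1)c_{V_\mu}.
\]
Then $\|a\|\|b\|\leq C_\tau L^2e^{2\varepsilon_0|\lambda|}\|\zeta\|$. By Definition \ref{def:rep} the intertwiner \eqref{eq:T} is $T=(f^*\otimes1)H_{V_\mu\otimes V_\nu}$. By naturality
\[
\Phi^{\lambda_j}_{\mu,\nu}(T)=f_j^*H_{\lambda_j}=\langle A_j\zeta,\theta(\lambda_j)\rangle,
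\]
and likewise for $j-1$. Since $\zeta$ is arbitrary, Theorem \ref{thm:key} gives
\begin{equation}\label{eq:rel}
\|A_j^*\theta(\lambda)-A_{j-1}^*\theta(\lambda+\alpha_i)\|\leq C_\tau L^2\,\Gamma(\lambda).
\end{equation}

We use \eqref{eq:rel} for two values of $j$. For $j=k$, Lemma \ref{lem:A} shows that $A_j$ and $A_{j-1}$ are $1+O(q^{2k})$. By \eqref{eq:theta} the norms of $\theta(\lambda)$ and $\theta(\lambda+\alpha_i)$ are at most $C_\tau Le^{2\varepsilon_0|\lambda|}$. Hence
\begin{equation}\label{eq:rel1}
\|\theta(\lambda)-\theta(\lambda+\alpha_i)\|\leq C_\tau L^2\,\Gamma(\lambda).
\end{equation}
Next take $j=2k-r$ with $1\leq r<k$. By \eqref{eq:rel} and \eqref{eq:rel1} we have $\|(A_{j-1}-A_j)^*\theta(\lambda)\|\leq C_\tau L^2\,\Gamma(\lambda)$. Since $j-1\geq r$ and $n-j\geq r$, Lemma \ref{lem:A} gives
\[
A_{j-1}-A_j=q_i^{2r-1}(1-q_i^2)\bigl(E_i^*E_i+O(q^{2r})\bigr).
\]
Therefore
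\[
\|E_i^*E_i\,\theta(\lambda)\|\leq C_\tau q_i^{-2r}L^2\,\Gamma(\lambda)+C_\tau q^{2r}\|\theta(\lambda)\|,
\]
with $C_\tau$ independent of $r$. The operator $\sum_iE_i^*E_i$ is invertible on $V_\tau[0]$, because $V_\tau$ has no highest weight vector of weight $0$. Sum over $i$, and fix $r$, depending only on $K$, $q$ and $\tau$, so large that the last term can be absorbed in the left hand side. This gives $\|\theta(\lambda)\|\leq C_\tau L^2\,\Gamma(\lambda)$ as soon as $k>r$, and \eqref{eq:theta} finishes the proof.
\end{proof}

\subsection{The projection onto the invariant vectors}

\begin{proof}[Proof of Theorem \ref{thm:T}]
Let $\xi,\eta\in Z_0$ be unit vectors, and take $j$, $\mu$, $\nu$ as in Lemma \ref{lem:choice}. For $a=c_{V_\nu}(1\otimes\xi)$ and $b=(\eta^*\otimes1)c_{V_\mu}$ we have $T=(\eta^*\otimes1)c_{V_\mu\otimes V_\nu}(1\otimes\xi)$. So $\Phi^{\lambda_j}_{\mu,\nu}(T)=\langle\eta,\pi_{\lambda_j}\xi\rangle$, and likewise for $j-1$. Theorem \ref{thm:key} gives $\|\pi_\lambda-\pi_{\lambda+\alpha_i}\|\leq CL^2\,\Gamma(\lambda)$ for $h(\lambda)\geq10$. By Lemma \ref{lem:sum} the norm limits $\Pi_{\lambda+Q}=\lim_t\pi_{\lambda+2t\rho}$ exist. Put
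\[
\Pi=\frac1{|S|}\sum_{\lambda\in S}\Pi_{\lambda+Q}.
\]
The stated rate follows from Lemma \ref{lem:sum} and \eqref{eq:Gamma} if $2t\geq h_0$, and then from $\|\pi_\lambda\|\leq Le^{\varepsilon_0|\lambda|}$ for the remaining $t$.

Next we determine the range. Let $\tr_\lambda$ be the normalised right partial trace over $V_\lambda$. It is contractive and it preserves intertwiners. For $\xi\in Z_0$ the vector $\tr_\lambda(c_{V_\lambda}(1\otimes\xi))$ lies in $Z_0$, so it equals $\pi_\lambda\xi$ by \eqref{eq:pi}. By Definition \ref{def:rep} we get, for $\kappa\in X_+$,
\begin{equation}\label{eq:conv}
c_{V_\kappa}(1\otimes\pi_\lambda\xi)=\tr_\lambda\bigl(c_{V_\kappa\otimes V_\lambda}(1\otimes\xi)\bigr).
\end{equation}
Replace $\lambda$ by $\lambda+2t\rho$. The constituents of $V_\kappa\otimes V_{\lambda+2t\rho}$ have highest weights $\lambda+\omega+2t\rho$, where $\omega\in\kappa+Q$ is one of the finitely many weights of $V_\kappa$.

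First compose \eqref{eq:conv} with $\eta\otimes1$, where $\eta\colon Z\to V_\tau$ is an intertwiner and $\tau\neq0$. The norm of the right hand side is then at most $\max_\omega\|H_{\lambda+\omega+2t\rho}\|$. This tends to $0$ as $t\to\infty$ by Proposition \ref{prop:decay} and \eqref{eq:Gamma}. Next compose with $\eta^*\otimes1$ for $\eta\in Z_0$. The operator under the partial trace acts on the constituents by the scalars $\langle\eta,\pi_{\lambda+\omega+2t\rho}\,\xi\rangle$, which all tend to $\langle\eta,\Pi_{\lambda+\kappa+Q}\,\xi\rangle$. These two kinds of maps separate the points of $Z$, so
\[
c_{V_\kappa}(v\otimes\Pi_{\lambda+Q}\,\xi)=\Pi_{\lambda+\kappa+Q}\,\xi\otimes v,\qquad v\in V_\kappa.
\]
Averaging over $\lambda\in S$ shows that $\Pi\xi$ is invariant. Conversely, an invariant vector is fixed by every $\pi_\lambda$, and hence by $\Pi$. So $\Pi$ is an idempotent onto the invariant vectors.

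For the last statement we use the $*$-automorphism of $\Uq(\g)$ given by $\Psi(E_i)=q_iF_i$, $\Psi(F_i)=q_i^{-1}E_i$, $\Psi(K_i)=K_i^{-1}$, cf. \cite[Rem.~4.2]{AKR}. It reverses the comultiplication, and the twisted module $V_\lambda^\Psi$ is isomorphic to $V_{\bar\lambda}$, where $\bar\lambda$ is the highest weight of $\bar V_\lambda$. Let $\sigma$ denote the flip. Then $c'_{V^\Psi}=\sigma c_V^*\sigma$ defines a representation $(Z^\Psi,c')$ with the same growth bound, and $\pi'_{\bar\lambda}=\pi_\lambda^*$. Since $\bar\rho=\rho$, its idempotent is $\Pi^*$. The previous part of the proof gives $c_V^*(\Pi^*\eta\otimes v)=v\otimes\Pi^*\eta$ for all $\eta\in Z$. Taking adjoints, we find $(\Pi\otimes1)c_V=\sigma(1\otimes\Pi)=c_V(1\otimes\Pi)$.
\end{proof}

\appendix

\section{The branching rule and Clebsch-Gordan coefficients}\label{app:cgc}

\begin{proof}[Proof of Lemma \ref{lem:branch}]
The space $W_\mu\otimes W_\nu$ is the sum of the weight spaces of $V_\mu\otimes V_\nu$ of weights $\mu+\nu-k\alpha_i$, $k\geq0$. It is annihilated by $E_l$ for $l\neq i$. So the highest weight vectors of weight $\lambda_j$ for $\Uq(\g)$ are exactly the highest weight vectors of that weight for $\mathcal U_i$ in $W_\mu\otimes W_\nu$. The lemma now follows from the Clebsch-Gordan decomposition for $\mathcal U_i$.
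\end{proof}

Write $\beta_jv_{\lambda_j}=\sum_{k=0}^jC_k\,e_k\otimes e_{j-k}$. The coefficient of $e_{k-1}\otimes e_{j-k}$ in $\Delta(E_i)\beta_jv_{\lambda_j}=0$ gives
\[
|C_k|\,\|E_ie_k\|=|C_{k-1}|\,q_i^{m-2k+2}\,\|E_ie_{j-k+1}\|,
\]
where the first norm is taken in $W_\mu$ and the second in $W_\nu$. By \eqref{eq:rankone} we obtain
\begin{equation}\label{eq:cgc}
\frac{|C_k|^2}{|C_{k-1}|^2}=q_i^{2(m-j+1)}\,\frac{(1-q_i^{2(j-k+1)})(1-q_i^{2(n-j+k)})}{(1-q_i^{2k})(1-q_i^{2(m-k+1)})},\qquad1\leq k\leq j.
\end{equation}
The numbers $|C_k|^2$ are the coefficients of an extreme diagonal entry of the rank one spherical function on the torus, cf. \cite[Prop.~5.2(ii)]{AKR}.

\section{Interpolation on the $q$-Racah lattice}\label{app:int}

Let $J$ and $N$ be integers with $N>2J\geq0$, and put $y_k=q^{2k}+q^{2(N-k)}$. For $0\leq k<l\leq J$ we have
\begin{equation}\label{eq:nodes}
y_k-y_l=q^{2k}(1-q^{2(l-k)})(1-q^{2(N-k-l)})>0.
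\end{equation}

\begin{lemma}\label{lem:int}
Let $p$ be a polynomial of degree $s$, and let $s<j\leq J$. Then
\[
|p(y_j)-p(y_{j-1})|\leq\frac{q^{2(j-s-1)}}{(1-q^2)(q^2;q^2)_\infty^3}\sum_{k=0}^s|p(y_k)|.
\]
\end{lemma}

\begin{proof}
By Lagrange interpolation $p=\sum_{k=0}^sp(y_k)\ell_k$, where $\ell_k(y)=\prod_l(y-y_l)/(y_k-y_l)$. Here and below $l$ runs over $\{0,\dots,s\}\setminus\{k\}$. By \eqref{eq:nodes},
\[
\prod_l|y_k-y_l|\geq(q^2;q^2)_\infty^3\prod_lq^{2l}.
\]
Indeed, $q^{2\min(k,l)}\geq q^{2l}$, and in each of the three products $\prod_{l<k}(1-q^{2(k-l)})$, $\prod_{l>k}(1-q^{2(l-k)})$ and $\prod_l(1-q^{2(N-k-l)})$ the exponents are distinct positive even integers.

For $y\in[y_j,y_{j-1}]$ and $l\leq s\leq j-1$ we have $0\leq y_l-y\leq y_l-y_j\leq q^{2l}$. By the product rule,
\[
|\ell_k'(y)|\leq\frac1{(q^2;q^2)_\infty^3}\sum_lq^{-2l}\leq\frac{q^{-2s}}{(1-q^2)(q^2;q^2)_\infty^3}.
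\]
Integrate over $[y_j,y_{j-1}]$, which has length at most $q^{2(j-1)}$.
\end{proof}

\end{document}
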